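\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}[lem]{Definition}
\newtheorem{theo}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{assu}[lem]{Assumption}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ii}{\mathrm i}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\CE}{\mathrm{C}\beta\mathrm{E}}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title{Extreme gaps in the beta-ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 60G70, 60G55}
\keywords{Beta ensembles, largest gap, smallest gap, Gumbel law, Poisson approximation}

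\begin{abstract}
For beta-ensembles with real analytic potential, and for the circular beta-ensemble, we show that the largest and the smallest gaps of the bulk converge to two independent Poisson processes, for every $\beta>0$. In particular the largest gap has Gumbel fluctuations. This was known for $\beta=2$, and open already for the GOE and the GSE.
\end{abstract}

\maketitle

\section{Introduction}

A $\beta$-ensemble is a random family $\lambda_1<\dots<\lambda_N$ with density proportional to
\begin{equation}\label{line}
\prod_{j<k}(\lambda_k-\lambda_j)^\beta\,\exp\Big(-\frac{N\beta}2\sum_{k=1}^N V(\lambda_k)\Big).
\end{equation}
For $V(x)=x^2/2$ and $\beta=1,2,4$ this is the spectrum of the GOE, GUE and GSE. The circular ensemble $\CE_N$ consists of $N$ angles with density proportional to $\prod_{j<k}|e^{\ii\theta_j}-e^{\ii\theta_k}|^\beta$. On the global scale, the empirical distribution of \eqref{line} converges to an equilibrium measure $\mu_V$. On the local scale, a typical gap of the bulk has order $1/N$ and is described by the $\Sine$ process. Neither limit describes the largest or the smallest gap, since these are decided by local events of probability about $1/N$.

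The determinantal case $\beta=2$ is well understood. After Vinson \cite{Vin}, Ben Arous and Bourgade \cite{BAB} proved that the smallest gaps of the CUE and the GUE are asymptotically Poisson, and found the first order of the largest ones. Feng and Wei \cite{FW1} obtained the Gumbel fluctuations of the largest gaps, and Charlier \cite{Ch} has recently extended their theorem to general unitary invariant ensembles. For $\beta\ne2$, the smallest gaps were treated for the circular ensemble with integer $\beta$ \cite{FW2}, for the GOE \cite{FTW} and for the GSE \cite{FLY}. Comparison theorems \cite{FG,Bou,LLM} transfer extreme gap statistics from the Gaussian ensembles to other models, but do not compute them. To our knowledge, the limit law of the largest gap was not known for any $\beta\neq2$, nor that of the smallest gap for any non-integer $\beta$.

To study the crowding near the top of the spectrum, Donati-Martin and Rouault \cite{DMR}, following Perret and Schehr \cite{PS}, look at the ensemble from its rightmost particle. In these coordinates the Vandermonde determinant depends only on the shape of the configuration, and the position is felt only through the potential. In their work this produces a flat direction in a rate function. We use a similar recentring for a block of particles in the bulk.

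Here we determine the extreme gaps for all $\beta>0$. For instance, the largest gap $M_N$ of $\CE_N$ satisfies
\begin{equation}\label{intro}
NM_N=8\sqrt{\frac{\ln N}{\beta}}+4-\frac8\beta+\frac{4}{\sqrt{\beta\ln N}}
\Big[\frac18\Big(\frac\beta2+\frac2\beta+1\Big)\ln\ln N+\ln C_\beta+\xi_N\Big],
\end{equation}
where $\xi_N$ converges to the standard Gumbel law and $C_\beta$ is given in \eqref{Cbeta}.

Seen from one of its particles, a short block hardly feels the potential: its law is a pure Vandermonde weight with some particles frozen. Two facts then drive the proof. First, because translation is a flat direction, the response of a free particle to a displacement of the frozen ones is an average along a random walk. Second, because the Vandermonde determinant is also homogeneous, the position of this walk is a martingale. Two walks started from neighbours therefore fail to meet with a probability at most proportional to the gap between them. As a result, the frozen particles change a gap only by a factor close to $1$, up to events of superpolynomially small probability. This is precise enough for both tails.

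Conditioning on the outer particles and interpolating between boundary conditions is the scheme of Erd\H os and Yau \cite{EY}, who obtain gap universality for $\beta\ge1$ with an additive error. The random walk representation goes back to \cite{HS,NS}. Couplings of Dyson dynamics were used for extreme gaps in \cite{Bou,LLM}, and a cancellation related to our martingale underlies the observable of \cite{Bou}. The ordered coupling of the two walks is an infinitesimal relative of the gap monotonicity of \cite{AH}. The large gap asymptotics of $\Sine$ are taken from Valk\'o and Vir\'ag \cite{VV}.

The results are stated in Section \ref{s2} and proved in Section \ref{s3}. The proofs use some direct estimates on the circular ensemble, given in Section \ref{s4}, and a rigidity bound, given in the Appendix (Section \ref{s5}). These last two sections do not depend on Section \ref{s3}.

\section{Assumptions and main result}\label{s2}

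We fix $\beta>0$ and work under the following hypothesis.

\begin{assu}\label{assu}
$V$ is real analytic on $\RR$ and $V(x)/\ln|x|\to\infty$ as $|x|\to\infty$.
\end{assu}

Then $\mu_V$ is supported on finitely many compact intervals, and it has a continuous density $\rho$ which is real analytic where it is positive \cite{DKM}. Let $I$ be a compact interval of positive length on which $\rho>0$. Let $\bar\lambda_i$ be the smallest number such that $\mu_V((-\infty,\bar\lambda_i])=i/N$. The normalized gaps are
\[
g_i=N\rho(\bar\lambda_i)(\lambda_{i+1}-\lambda_i),\qquad i\in\cI_N:=\{i:\bar\lambda_i\in I\}.
\]

In $\CE_n$ we choose one of the points uniformly at random, call its angle $\theta_0$, and list the angles increasingly, with $\theta_{j+n}=\theta_j+2\pi$. The normalized gaps $g_j=n(\theta_{j+1}-\theta_j)/2\pi$ have a common law $\nu_n$, of mean $1$. For $\CE_N$ we use the conventions $I=[0,1]$, $\rho=1$, $\bar\lambda_i=i/N$ and $\cI_N=\{1,\dots,N\}$.

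Unless otherwise stated, $c$ and $C$ denote positive constants depending only on $\beta,V,I$. We set
\[
a=\frac{\beta\pi^2}{16},\qquad \gamma=\frac14\Big(\frac\beta2+\frac2\beta-3\Big).
\]
Let $E_\beta(t)$ be the probability that $\Sine$, scaled to have density one, has no point in $[0,t]$. We shall use the following known facts.

\begin{theo}\label{known}
The probability that $\CE_n$ has no point in a given arc of length $2\pi t/n$ converges to $E_\beta(t)$. There is a constant $\kappa_\beta\in(0,\infty)$ such that
\begin{equation}\label{VV}
E_\beta(t)\sim\kappa_\beta(2\pi t)^{\gamma}\exp\Big(-at^2+\frac{\pi(\beta-2)}4\,t\Big),\qquad t\to\infty .
\end{equation}
\end{theo}

The convergence is in \cite{KS}, the limit is identified with $\Sine$ in \cite{Nak}, and \eqref{VV} is the main theorem of \cite{VV}. We do not evaluate $\kappa_\beta$ here. Put
\begin{gather}
C_\beta=\frac{\pi\sqrt\beta}{2}\Big(\frac8{\sqrt\beta}\Big)^{\gamma}e^{(\beta-2)^2/(4\beta)}\kappa_\beta,\qquad
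D_\beta=\frac{(\pi\beta)^\beta\,\Gamma(1+\beta/2)^3}{\Gamma(1+\beta)\Gamma(1+3\beta/2)},\label{Cbeta}\\
\ell(t)=\frac{\pi\sqrt\beta}4\,t-\frac{\beta-2}{2\sqrt\beta}.\nonumber
\end{gather}
We first describe the law of one gap.

\begin{prop}\label{tails}
The laws $\nu_n$ converge weakly to a probability $\nu$ on $[0,\infty)$, and
\begin{align}
\nu((t,\infty))&\sim C_\beta\,\ell(t)^{1+\gamma}e^{-\ell(t)^2},& t&\to\infty,\label{big}\\
\nu([0,s))&\sim \frac{D_\beta}{\beta+1}\,s^{\beta+1},& s&\to0.\label{small}
\end{align}
\end{prop}

The normalization of the large gaps is given by the increasing affine map
\[
\Psi_m(t)=2\sqrt{\ln m}\,\big(\ell(t)-\sqrt{\ln m}\big)-\frac{1+\gamma}2\ln\ln m-\ln C_\beta .
\]
Indeed, \eqref{big} implies that for every real $x$,
\begin{equation}\label{norm}
m\,\nu\big((\Psi_m^{-1}(x),\infty)\big)\to e^{-x},\qquad m\to\infty .
\end{equation}
Our main result is the following.

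\begin{theo}\label{main}
Let $\beta>0$, and consider either \eqref{line} under Assumption \ref{assu} or $\CE_N$. The point processes
\[
\sum_{i\in\cI_N}\delta_{(\bar\lambda_i,\Psi_N(g_i))}\ \text{ on } I\times(-\infty,\infty],\qquad
\sum_{i\in\cI_N}\delta_{(\bar\lambda_i,N^{1/(\beta+1)}g_i)}\ \text{ on } I\times[0,\infty)
\]
converge jointly in distribution, for the vague topology, to two independent Poisson processes with intensities
\[
\rho(\lambda)e^{-x}\,d\lambda\,dx\qquad\text{and}\qquad D_\beta\,\rho(\lambda)u^\beta\,d\lambda\,du .
\]
\end{theo}

Formula \eqref{intro} is a special case. On the line one may also ask for the extreme gaps without normalization. The largest ones then lie near the minima of $\rho$.

\begin{cor}\label{raw}
Under Assumption \ref{assu}, let $\rho_*=\min_I\rho$ and
\[
m_N=N\int_I N^{-2(\rho(\lambda)/\rho_*-1)}\rho(\lambda)\,d\lambda .
\]
\begin{enumerate}
\item For $x\in\RR$, the number of $i\in\cI_N$ such that $\Psi_{m_N}\big(N\rho_*(\lambda_{i+1}-\lambda_i)\big)>x$ converges in law to a Poisson variable of mean $e^{-x}$. In particular,
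\[
\PP\Big(\Psi_{m_N}\big(N\rho_*\max_{i\in\cI_N}(\lambda_{i+1}-\lambda_i)\big)\le x\Big)\to\exp(-e^{-x}).
\]
\item For $u>0$, the number of $i\in\cI_N$ such that $\lambda_{i+1}-\lambda_i<uN^{-(\beta+2)/(\beta+1)}$ converges in law to a Poisson variable of mean
\[
\frac{D_\beta}{\beta+1}\,u^{\beta+1}\int_I\rho(\lambda)^{\beta+2}d\lambda .
\]
\end{enumerate}
\end{cor}

\begin{rem}
In the Gaussian case $\rho(\lambda)=\sqrt{4-\lambda^2}/2\pi$. If $I=[b',b]$ with $|b'|<b<2$, then
\[
m_N\sim\frac{(4-b^2)^{3/2}}{4\pi b}\,\frac N{\ln N},
\]
and this value is doubled if $b'=-b$. For $\beta=1$ and $\beta=4$ we obtain the largest gaps of the GOE and the GSE, with $\gamma=-1/8$ in both cases. For $\beta=2$ we have $\gamma=-1/4$, $\kappa_2=2^{7/12}e^{3\zeta'(-1)}$ and $D_2=\pi^2/3$, and we recover the constants of \cite{FW1} and \cite{BAB}.
\end{rem}

A \emph{half-line} is a set $A=[0,t)$ or $A=(t,\infty)$ with $t>0$. Both results above follow from one approximation statement.

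\begin{prop}\label{poisson}
Fix an integer $r$. For $i\in\cI_N$, let $B_i$ be a disjoint union of at most $r$ sets, each of which is a half-line or the difference of two nested half-lines. Let $p_i$ be the largest $\nu$-mass of the half-lines used for $B_i$. Assume that $\max_ip_i\le N^{-1+o(1)}$ and $\sum_ip_i=O(1)$. Then $\#\{i\in\cI_N:g_i\in B_i\}$ has mean $\sum_i\nu(B_i)+o(1)$, and its total variation distance to the Poisson law of mean $\sum_i\nu(B_i)$ tends to $0$.
\end{prop}

We now state the estimate on which everything rests. Let $K$ be a large integer and $M=K^4$. An index $j$ is \emph{free} if $|j|\le K$ and \emph{frozen} if $K<|j|\le M$. Let $y$ be a strictly increasing family indexed by the frozen indices. We denote by $Q_y$ the law of $x_{-M}<\dots<x_M$, where $x_j=y_j$ for frozen $j$ and the free coordinates have density proportional to
\[
\prod_{-M\le j<k\le M}(x_k-x_j)^\beta .
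\]
When $y_j=j$ for all frozen $j$, we write $Q_*$.

\begin{defi}\label{approx}
For a half-line $A$ with endpoint $t$ and for $h\in\RR$, let $A^h$ be $[0,te^h)$ or $(te^{-h},\infty)$, according to the type of $A$. A \emph{gap event} is a set
\[
\cA=\{x_{i+1}-x_i\in A,\ x_{j+1}-x_j\in A'\},\qquad |i|,|j|\le 2K/3,
\]
where $A,A'$ are half-lines and $i=j$ is allowed. We define $\cA^h$ by replacing $A,A'$ with $A^h,A'^h$. We let $t(\cA)$ be the minimum of $1$ and the two endpoints.

For two laws depending on $K$, we write $P\approx_KP'$ if there is $c>0$ such that, for all large $K$ and all gap events,
\[
P(\cA)\le(1+K^{-c})\,P'\big(\cA^{K^{-c}}\big)+e^{-K^c}/t(\cA),
\]
and the same holds with $P$ and $P'$ exchanged. For laws on $[0,\infty)$ we use the same notation, with half-lines in place of gap events.
\end{defi}

This relation is transitive, at the cost of decreasing $c$. For laws on $[0,\infty)$ it does not change when $K$ is replaced by a positive power of $K$.

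\begin{prop}\label{key}
Let $K$ be large. Assume that $|y_j-j|\le K^{1/4}$ for all frozen $j$, and that $Q_y(\max_j|x_j-j|>K^{1/4})\le\delta$. Then for every gap event, with $h=4K^{-1/4}$,
\[
Q_y(\cA)\le Q_*(\cA^h)+CK^2\big(\delta+e^{-cK^{1/4}}\big)/t(\cA).
\]
The same inequality holds with $Q_y$ and $Q_*$ exchanged.
\end{prop}

To apply this around an index $i$, we look at the spectrum from the particle $i+K+1$. For $|j|\le M$ we set
\begin{equation}\label{seen}
x_j=K+1+\begin{cases}N\rho(\bar\lambda_i)(\lambda_{i+j}-\lambda_{i+K+1})&\text{on the line},\\[2pt]
\frac n{2\pi}(\theta_{i+j}-\theta_{i+K+1})&\text{for }\CE_n.\end{cases}
\end{equation}
On the line, let $\cF_i$ be generated by the $\lambda_l$ with $|l-i|>K$. On the circle, let it be generated by the differences $\theta_{i+l}-\theta_{i+K+1}$ with $K<l<n-K$.

\begin{cor}\label{local}
Consider either \eqref{line} with $K=\lfloor N^{1/40}\rfloor$ and $i\in\cI_N$, or $\CE_n$ with $K^8\le n\le K^{41}$. Outside an event of probability at most $e^{-K^c}$,
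\[
\PP(x\in\cdot\mid\cF_i)\approx_KQ_*,
\]
with constants uniform in $i$, in $n$ and in the conditioning. Consequently $\PP(x\in\cdot)\approx_KQ_*$.
\end{cor}

\section{Proofs}\label{s3}

The short deductions come first. Proposition \ref{key}, whose proof uses none of the other statements, is treated last.

\subsection{Proof of Theorem \ref{main} and Corollary \ref{raw}}
View the two point processes as a single one on the disjoint union of their state spaces. Take a finite union of rectangles $I'\times(x,x']$ in the first space and $I'\times[u,u')$ in the second, where the $I'$ are subintervals of $I$. The number of points in this set has the form considered in Proposition \ref{poisson}, and $p_i=O(1/N)$ by \eqref{small} and \eqref{norm}. By the same formulas, $\sum_i\nu(B_i)$ converges to the announced intensity of the set. So the mean number of points and the void probability both converge to those of the Poisson process. Kallenberg's criterion \cite{Kal} gives Theorem \ref{main}.

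Part (2) of the corollary follows in the same way, with $B_i=[0,\rho(\bar\lambda_i)uN^{-1/(\beta+1)})$.

For part (1), put $v=\rho/\rho_*-1$ and $L(z)=\int_Ie^{-zv}\rho\,d\lambda$. The function $v$ is analytic, nonnegative and nonconstant on $I$, and it has a zero. By Laplace's method, $L(z)\sim cz^{-1/q}$ as $z\to\infty$, where $q$ is the largest order of its zeros in $I$. Note that $m_N=NL(2\ln N)=N^{1+o(1)}$.

Write $G(t)=\nu((t,\infty))$. Take $t=\Psi_{m_N}^{-1}(x)$ and $B_i=(t(1+v(\bar\lambda_i)),\infty)$. Then $G(t)\sim e^{-x}/m_N$ and $at^2\sim\ln N$. By \eqref{big}, uniformly on $I$,
\[
G(t(1+v))=(1+o(1))\,G(t)\exp\big(-(1+o(1))(2v+v^2)\ln N\big).
\]
The region $v>(\ln N)^{-1/2}$ is negligible in $\sum_i\nu(B_i)$. Since $L$ is regularly varying, this sum is equivalent to $NG(t)L(2\ln N)$, which tends to $e^{-x}$. Proposition \ref{poisson} applies. \qed

\subsection{Proof of Corollary \ref{local}}
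On the line, let $\Omega$ be the event that $|N\mu_V((-\infty,\lambda_l])-l|\le K^{1/5}$ for all $l$. On the circle, extend \eqref{seen} to all integers $j$, and let $\Omega$ be the event that $|x_j-j|\le K^{1/4}$ for all $j$. By Proposition \ref{rig} and \eqref{circrig} respectively, $\PP(\Omega^c)\le e^{-2K^c}$.

In both cases $\Omega$ implies $|x_j-j|\le K^{1/4}$ for $|j|\le M$. On the line this holds because $x_j=j+O(K^{1/5}+M^2/N)$.

By Markov's inequality, $\PP(\Omega^c\mid\cF_i)\le e^{-K^c}$ outside an event of probability $e^{-K^c}$. Fix such a conditioning, and let $y$ be the frozen part of $x$. The conditioned particles satisfy the bounds that define $\Omega$. We claim that the conditional law of $x$ has density $1+O(1/K)$ with respect to $Q_y$, uniformly. Proposition \ref{key} then applies with $\delta=2e^{-K^c}$ and gives the result.

On the line, this density is proportional to $\exp(-\beta\sum_{|j|\le K}W(\lambda_{i+j}))$, where
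\[
W(\lambda)=\frac N2V(\lambda)-\sum_{|l-i|>M}\ln|\lambda-\lambda_l| .
\]
The free particles stay within $CK/N$ of $\bar\lambda_i$, and there $V'(\lambda)/2=\mathrm{p.v.}\int\rho(z)(\lambda-z)^{-1}dz$. Compare $\sum_{l>i+M}\delta_{\lambda_l}$ with the restriction of $N\mu_V$ to $(\bar\lambda_{i+M},\infty)$. Their distribution functions differ by at most $K$, and both measures are at distance at least $cM/N$ from $\lambda$. The same is true on the left. Integration by parts, followed by the smoothness of $\rho$, gives
\[
W'(\lambda)=N\,\mathrm{p.v.}\!\int_{\bar\lambda_{i-M}}^{\bar\lambda_{i+M}}\frac{\rho(z)\,dz}{\lambda-z}+O\Big(\frac{NK}M\Big)
=O\Big(\frac{NK}M+M\Big)=O\Big(\frac N{K^3}\Big).
\]
Hence the oscillation of $\sum_{|j|\le K}W(\lambda_{i+j})$ is $O(1/K)$.

On the circle, the density is proportional to a product of two terms. The first consists of $O(KM)$ factors $(\sin u/u)^\beta$ with $u=O(M/n)$, so it equals $1+O(KM^3/n^2)=1+O(1/K)$. The second is $\exp(-\beta\sum_{|j|\le K}W(x_j))$, where now
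\[
W'(z)=\sum_{M<l<n-M}\frac\pi n\cot\frac{\pi(x_l-z)}n .
\]
Here $x_l-z=l+O(K)$, and $\sum_{M<l<n-M}\cot(\pi l/n)=0$. Thus $W'=O(K/M)$, and the oscillation of the sum is again $O(K^3/M)=O(1/K)$. \qed

\subsection{Proof of Proposition \ref{tails}}
If $n\le n'\le2n$, Corollary \ref{local} applies to both $\CE_n$ and $\CE_{n'}$ with $K=\lfloor n^{1/8}\rfloor$. So $\nu_n\approx_n\nu_{n'}$. Each of the three errors in Definition \ref{approx} is summable along $n,2n,4n,\dots$, so this relation holds uniformly in $n'\ge n$.

The sequence $(\nu_n)$ is tight, since all its terms have mean $1$. Two limit points $\nu,\nu'$ satisfy $\nu(A)\le\nu'(A^h)$ for every half-line and every $h>0$, and conversely. Hence they coincide. Letting $n'\to\infty$ and decreasing $c$, we obtain
\begin{equation}\label{nun}
\nu_n\approx_n\nu .
\end{equation}

Given a small $s$, choose $n=\lfloor s^{-(\beta\wedge1)/10}\rfloor$. Then $e^{-n^c}/s=o(s^{\beta+1})$. So \eqref{small} follows from \eqref{nun} and from Lemma \ref{smallcirc} applied at $s\exp(\pm n^{-c})$.

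By rotation invariance, a given arc of length $2\pi t/n$ is empty with probability $\int(g-t)_+\,\nu_n(dg)$. With $G(t)=\nu((t,\infty))$, Theorem \ref{known} therefore gives
\[
E_\beta(t)-E_\beta(t')=\int_t^{t'}G(u)\,du,\qquad t<t'.
\]
For fixed $h>0$, \eqref{VV} yields $E_\beta(t\pm h/t)/E_\beta(t)\to e^{\mp2ah}$. Since $G$ is nonincreasing,
\[
\frac{1-e^{-2ah}}h\le\liminf_{t\to\infty}\frac{G(t)}{tE_\beta(t)}\le\limsup_{t\to\infty}\frac{G(t)}{tE_\beta(t)}\le\frac{e^{2ah}-1}h .
\]
Letting $h\to0$ gives $G(t)\sim2atE_\beta(t)$. Completing the square in \eqref{VV} turns this into \eqref{big}. \qed

\subsection{Proof of Proposition \ref{poisson}}
Let $K=\lfloor N^{1/40}\rfloor$ and $Y_i=1_{\{g_i\in B_i\}}$. Let $\mathcal N_i$ be the set of $j\in\cI_N$ at distance at most $K+1$ from $i$, the distance being cyclic on the circle. By \cite[Theorem 1]{AGG}, the total variation distance between $\sum_iY_i$ and the Poisson law with the same mean is at most $b_1+b_2+b_3$, where
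\begin{gather*}
b_1=\sum_i\sum_{j\in\mathcal N_i}\EE Y_i\,\EE Y_j,\qquad b_2=\sum_i\sum_{j\in\mathcal N_i\setminus\{i\}}\EE[Y_iY_j],\\
b_3=\sum_i\EE\,\big|\EE[Y_i\mid Y_j,\ j\notin\mathcal N_i]-\EE Y_i\big| .
\end{gather*}

\subsubsection{One gap}
Apply Corollary \ref{local} to our ensemble and to $\CE_n$ with $n=K^8$, and then use \eqref{nun}. Outside an event of probability $e^{-K^c}$ we get $\PP(g_i\in\cdot\mid\cF_i)\approx_K\nu$.

Let $A$ be a half-line with $N^{-2}\le\nu(A)\le N^{-1/2}$. By Proposition \ref{tails}, its endpoint lies between $cN^{-2}$ and $C\sqrt{\ln N}$, and $\nu(A^{\pm K^{-c}})\sim\nu(A)$ uniformly. A half-line of smaller mass is contained in one whose mass is between $N^{-2}$ and $2N^{-2}$. So there is a sequence $\varepsilon_N\to0$ such that, outside the exceptional event,
\[
|\PP(g_i\in A\mid\cF_i)-\nu(A)|\le\varepsilon_N\nu(A)+CN^{-2}\qquad\text{whenever }\nu(A)\le N^{-1/2}.
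\]
It follows that
\[
\EE\,\big|\EE[Y_i\mid\cF_i]-\nu(B_i)\big|\le2r\varepsilon_Np_i+CrN^{-2}.
\]
This proves the assertion on the mean. The $Y_j$ with $j\notin\mathcal N_i$ are $\cF_i$-measurable, so it also gives $b_3\to0$. Finally $b_1\le KN^{-1+o(1)}\to0$.

\subsubsection{Two gaps}
By Proposition \ref{tails}, all the $B_i$ are contained in one set $[0,s)\cup(t,\infty)$ with
\[
s^{\beta+1}=N^{-1+o(1)},\qquad e^{-at^2}=N^{-1+o(1)} .
\]
These relations persist when $s$ and $t$ are multiplied by $1+o(1)$.

Let $j\in\mathcal N_i\setminus\{i\}$. Apply Corollary \ref{local} around an index midway between $i$ and $j$. Both gaps have an index of modulus at most $2K/3$ in this block, and their normalization changes by a factor $1+O(K/N)$. We pass from $Q_*$ to $\CE_n$ with $n=K^8$, and use Lemma \ref{two}. This gives $\EE[Y_iY_j]\le n^4N^{-2+o(1)}$. Hence $b_2\le K^{33}N^{-1+o(1)}\to0$. \qed

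\subsection{Proof of Proposition \ref{key}}
Set
\[
\Lambda=K^{1/4},\qquad R=\lceil K^{1/2}\rceil,\qquad T=\lceil K^{3/4}\rceil,\qquad y^\tau_j=(1-\tau)y_j+\tau j\quad(0\le\tau\le1).
\]

\subsubsection{The dynamics}
To prevent collisions when $\beta$ is small, we strengthen the repulsion by means of a parameter $\eta\in(0,1]$. It will tend to $0$ with $K$, $y$ and $\cA$ fixed, and $o_\eta(1)$ refers to this limit, uniformly in $\tau$. Let
\[
w(r)=\beta\Big(\frac\eta r-\ln r\Big),\qquad H(x)=\sum_{j<k}w(x_k-x_j).
\]
Let $Q^\tau$ be the law whose frozen part is $y^\tau$ and whose free part has density proportional to $e^{-H}$. By dominated convergence, $Q^0\to Q_y$ and $Q^1\to Q_*$ in total variation as $\eta\to0$. Consider the diffusion
\begin{equation}\label{sde}
dx_i=\sqrt2\,dB_i+b_i(x)\,dt,\qquad b_i=-\partial_iH,\qquad |i|\le K,
\end{equation}
with frozen part $y^\tau$.

This diffusion never leaves the open simplex. Indeed, let $r$ be the smallest gap of $x$, and let $x^0$ be a fixed configuration with the same frozen part. With constants depending on $K,y,\eta$, we have $\Delta H\le Cr^{-3}$ and
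\[
\nabla H\cdot(x-x^0)=\sum_{j<k}w'(x_k-x_j)\big((x_k-x_j)-(x^0_k-x^0_j)\big)\ge cr^{-2}-C .
\]
So $\Delta H-|\nabla H|^2$ is bounded above, while $H\to\infty$ at the boundary. Thus \eqref{sde} is a non-explosive gradient diffusion, and it is reversible with respect to $Q^\tau$.

For free $i$ and any $j\ne i$, let $c_{ij}=w''(|x_i-x_j|)$. These rates decrease with the distance and satisfy $c_{ij}\ge\beta(x_i-x_j)^{-2}$. Since $H$ depends only on differences,
\begin{equation}\label{transl}
\sum_j\partial_jb_i\,u_j=\sum_{j\ne i}c_{ij}(u_j-u_i)\qquad\text{for every vector }u .
\end{equation}
Since $w'(r)+rw''(r)=\beta\eta r^{-2}$, we also have
\begin{equation}\label{dilat}
\Big|b_i+\sum_{j\ne i}c_{ij}(x_j-x_i)\Big|\le\cE(x):=\beta\eta\sum_{|k|\le K}\sum_{j\ne k}(x_k-x_j)^{-2}.
\end{equation}
For $\eta=0$ the left side vanishes, which reflects the homogeneity of the Vandermonde determinant. Moreover
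\begin{equation}\label{defect}
\int\cE\,dQ^\tau=o_\eta(1).
\end{equation}
To see this, put $q=\min(1,\beta/2)$. Then $\eta r^{-2}e^{-w(r)}\le C\eta^qr^{\beta-q-1}$, which is integrable at $0$. The other factors of $e^{-H}$ are bounded, and the normalizing constant is bounded below, uniformly in $\eta$ and $\tau$.

Run two solutions $x,x'$ of \eqref{sde}, with parameters $\tau,\tau'$ and the same Brownian motions. By \eqref{transl}, their difference $u=x'-x$ solves
\begin{equation}\label{diff}
\dot u_i=\sum_{j\neq i}\tilde c_{ij}(u_j-u_i)\quad(i\text{ free}),\qquad \dot u_j=0\quad(j\text{ frozen}),
\end{equation}
where $\tilde c_{ij}$ is the average of $c_{ij}$ over the segment from $x$ to $x'$. On the frozen indices, $|u_j|\le\Lambda|\tau'-\tau|$. The rates $\tilde c_{ij}$ are bounded below, because the simplices are bounded. By the maximum principle, $\|u\|_\infty$ is nonincreasing and $(\|u\|_\infty-\Lambda|\tau'-\tau|)_+$ decays exponentially.

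Start both solutions from equilibrium and take a weak limit point of their joint law as time tends to infinity. This is a coupling of $Q^\tau$ and $Q^{\tau'}$ such that
\begin{equation}\label{sup}
\|x'-x\|_\infty\le\Lambda|\tau'-\tau| .
\end{equation}
In particular $Q^\tau(\max_j|x_j-j|>2\Lambda)\le\delta+o_\eta(1)$.

We need this bound along a whole stationary path. The reversed path $x(T-t)$ solves \eqref{sde} with another Brownian motion $\hat B$. Subtracting the two equations removes the drift:
\[
\sqrt2\,\big(x(t)-x(s)\big)=B(t)-B(s)+\hat B(T-t)-\hat B(T-s).
\]
So the probability that some coordinate moves by more than $R/4$ during one of the intervals $[k,k+1]\subset[0,T]$, $k$ an integer, is at most $CKTe^{-cR^2}$. Therefore
\begin{equation}\label{path}
\PP\Big(\max_{t\le T}\max_j|x_j(t)-j|\ge R/2\Big)\le(T+1)\delta+Ce^{-cK}+o_\eta(1).
\end{equation}

\subsubsection{Two walks}
Given a path of \eqref{sde}, consider the walk on the indices which jumps from a free index $k$ to $j$ at rate $c_{kj}(x(t))$, and stops at the frozen indices. We couple two such walks $J,J'$. When they are at free indices $k<k'$, the rules are as follows.
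\begin{itemize}
\item For $j<k$, both jump to $j$ at rate $c_{k'j}$, and $J$ alone does so at rate $c_{kj}-c_{k'j}\ge0$.
\item For $j>k'$, both jump to $j$ at rate $c_{kj}$, and $J'$ alone does so at rate $c_{k'j}-c_{kj}\ge0$.
\item The jumps to indices in $[k,k']$ are made independently.
\end{itemize}
All these transitions preserve $J\le J'$. After meeting, the walks move together. If only one of them is stopped, the other continues with its own rates.

Let $\Gamma_i(x)$ be the probability that $J_T\neq J'_T$, when the diffusion starts from $x$ and the walks start from $i$ and $i+1$.

\begin{lem}\label{meet}
For $|i|\le2K/3$ we have $\Gamma_i(x)\le(x_{i+1}-x_i)/R+\cR(x)$, where $\cR\ge0$ and
\[
\int\cR\,dQ^\tau\le(T+1)\delta+Ce^{-cK^{1/4}}+o_\eta(1).
\]
\end{lem}

\begin{proof}
Let $X_t=x_{J_t}(t)$, $X'_t=x_{J'_t}(t)$ and $Z_t=X'_t-X_t$. Let $\sigma$ be the first time at which the walks meet or one of the following occurs:
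\begin{enumerate}
\item[(a)] $\max_j|x_j(t)-j|\ge R/2$ or $\int_0^t\cE(x(s))\,ds\ge1$;
\item[(b)] $Z_t\ge R$;
\item[(c)] $t=T$;
\item[(d)] $|X_t-X_0|\ge K/4$.
\end{enumerate}
Before $\sigma$, both indices have modulus at most $11K/12+3R$, so they are free. Hence $Z\ge0$ on $[0,\sigma]$. We bound the probability that $\sigma$ is reached without a meeting.

\emph{Case (a).} We include its probability in $\cR(x)$. Its integral is controlled by \eqref{path} and \eqref{defect}.

\emph{Case (b).} By \eqref{dilat}, up to time $\sigma$ each of $X$ and $X'$ is a local martingale plus a drift bounded by $\cE$. Since $Z\ge0$, optional stopping and Fatou's lemma give
\[
R\,\PP_x(Z_\sigma\ge R)\le x_{i+1}-x_i+2\,\EE_x\int_0^T\cE(x(s))\,ds .
\]
The last term goes into $\cR(x)$. Its integral is $o_\eta(1)$ by \eqref{defect}.

\emph{Case (c).} Before $\sigma$, each of the $R$ indices $j\in(J',J'+R]$ satisfies $x_j-X\le3R$. So the walks meet at rate at least $\beta/(9R)$. This case has probability at most $e^{-\beta T/(9R)}\le e^{-cK^{1/4}}$.

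\emph{Case (d), without (b).} The walks have not met, so each jump of $X$ up to time $\sigma$ was made by $J$ alone. Such a jump changes $Z$ by its size, and $Z$ stays in $[0,R)$. So all these jumps are smaller than $R$. Hence $X$ agrees on $[0,\sigma]$ with the process $\tilde X$ obtained from $X$ by removing the jumps of size at least $R$.

Before $\sigma$, an interval of length $R$ contains at most $2R+1$ particles. By \eqref{dilat}, $\tilde X$ is then a local martingale with jumps bounded by $R$, plus a drift bounded by
\[
\cE+\sum_{j:\,|x_j-X|\ge R}c_{Jj}\,|x_j-X|\le\cE+C\ln K .
\]
The total drift is at most $1+CT\ln K\le K/8$. The predictable quadratic variation grows at rate
\[
2+\sum_{j:\,0<|x_j-X|<R}c_{Jj}(x_j-X)^2\le CR+2R\cE,
\]
so it is at most $CRT$ at time $\sigma$. Bernstein's inequality for martingales bounds the probability of this case by
\[
2\exp\Big(-\frac{cK^2}{RT+RK}\Big)\le2e^{-c\sqrt K}.\qedhere
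\]
\end{proof}

\subsubsection{Moving the frozen particles}
Write $d_i=x_{i+1}-x_i$. Let $F$ be a smooth function of two variables with bounded first and second derivatives, evaluated at $(d_i,d_j)$. By \eqref{sup}, the map $\tau\mapsto\int F\,dQ^\tau$ is Lipschitz. We claim that
\begin{equation}\label{deriv}
\limsup_{\tau'\to\tau}\frac{\big|\int F\,dQ^{\tau'}-\int F\,dQ^\tau\big|}{|\tau'-\tau|}
\le2\Lambda\int\big(|\partial_1F|\,\Gamma_i+|\partial_2F|\,\Gamma_j\big)\,dQ^\tau .
\end{equation}

Start $x,x'$ from the coupling \eqref{sup} and run them until time $T$ with the same noise. Each is stationary, and \eqref{sup} holds at all times. Let $\tilde U$ be the propagator of \eqref{diff} from $0$ to $T$. Let $U$ be the propagator of the same equation with $c_{ij}(x(t))$ in place of $\tilde c_{ij}$. Both are stochastic matrices.

The law of the path $x$ does not depend on $\tau'$, and this path stays in a compact subset of the open simplex. So \eqref{sup} implies that $\tilde U-U\to0$ in $L^1$ as $\tau'\to\tau$. From $u(T)=\tilde Uu(0)$ we get
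\[
|u_{i+1}(T)-u_i(T)|\le\Lambda|\tau'-\tau|\Big(\sum_k|U_{i+1,k}-U_{i,k}|+o(1)\Big),
\]
with an error that tends to $0$ in $L^1$.

Row $i$ of $U$ is the law at time $T$ of the walk started from $i$ in the reversed environment $x(T-t)$. By reversibility, this environment is a solution of \eqref{sde} started from $x(T)$. The coupling inequality therefore gives
\[
\EE\Big[\sum_k|U_{i+1,k}-U_{i,k}|\ \Big|\ x(T)\Big]\le2\Gamma_i(x(T)).
\]
A first order Taylor expansion of $F$ at time $T$ now proves \eqref{deriv}.

\subsubsection{Conclusion}
Let $\cA=\{d_i\in A,\ d_j\in A'\}$, with endpoints $t,t'$. Set $\varsigma=1$ if $A=(t,\infty)$ and $\varsigma=-1$ if $A=[0,t)$, and define $\varsigma'$ likewise. Fix a smooth nondecreasing function $\psi$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. Let $\varepsilon=2K^{-1/4}$, so that $\varepsilon\ge2\Lambda/R$, and put
\[
F_\tau=\psi\Big(\tau+\frac\varsigma\varepsilon\ln\frac{d_i}t\Big)\,\psi\Big(\tau+\frac{\varsigma'}\varepsilon\ln\frac{d_j}{t'}\Big).
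\]
Then $1_\cA\le F_0$ and $F_1\le1_{\cA^{2\varepsilon}}$.

Write $\partial_\tau F_\tau=f_1+f_2$, according to the factor which is differentiated. We have $0\le f_1\le C$ and $|\partial_1F_\tau|=f_1/(\varepsilon d_i)$, and $f_1=0$ unless $d_i\ge t/2$. The same holds for $f_2$. The function $\tau\mapsto\int F_\tau\,dQ^\tau$ is Lipschitz. By \eqref{deriv} and Lemma \ref{meet}, for almost every $\tau$,
\begin{align*}
\frac d{d\tau}\int F_\tau\,dQ^\tau
&\ge\int\Big[f_1\Big(1-\frac{2\Lambda\Gamma_i}{\varepsilon d_i}\Big)+f_2\Big(1-\frac{2\Lambda\Gamma_j}{\varepsilon d_j}\Big)\Big]dQ^\tau\\
&\ge-\frac{C\Lambda}{\varepsilon\,t(\cA)}\Big((T+1)\delta+Ce^{-cK^{1/4}}+o_\eta(1)\Big).
\end{align*}
Integrating over $[0,1]$ and letting $\eta\to0$ proves the first inequality, since $2\varepsilon=h$. For the second one, apply the same argument to $\int F_\tau\,dQ^{1-\tau}$. \qed

\section{The circular ensemble}\label{s4}

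In this section, lengths are measured in the variable $x=n\theta/2\pi$. For a real function $f$ on the circle with Fourier coefficients $\hat f_k$, let $S_n(f)=\sum_{j=1}^nf(\theta_j)-n\hat f_0$.

We use two known results. The first is Johansson's extension of the strong Szeg\H o theorem (\cite{Joh}, see also \cite{Lam}): for a real trigonometric polynomial $f$,
\begin{equation}\label{szego}
\lim_{m\to\infty}\EE e^{S_m(f)}=\exp\Big(\frac2\beta\sum_{k\ge1}k|\hat f_k|^2\Big).
\end{equation}
The second is the model of Killip and Nenciu \cite{KN}, in the form used in \cite{KS}. Let $\alpha_0,\alpha_1,\dots$ be independent rotation invariant variables in the unit disc, such that $|\alpha_k|^2$ has law $\mathrm{Beta}(1,\beta(k+1)/2)$. Let $\omega$ be independent and uniform on the unit circle. Define $\Phi_0=\Phi_0^*=1$ and
\[
\Phi_{k+1}=z\Phi_k-\bar\alpha_k\Phi_k^*,\qquad\Phi^*_{k+1}=\Phi^*_k-\alpha_kz\Phi_k .
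\]
Then the zeros of $\chi_n=\Phi_{n-1}^*-\omega z\Phi_{n-1}$ form a $\CE_n$. The martingale in the next proof is the one used in \cite{CN}.

\begin{lem}\label{laplace}
For every $n$ and every real absolutely continuous $f$,
\[
\EE e^{S_n(f)}\le\exp\Big(\frac2\beta\sum_{k\ge1}k|\hat f_k|^2+\frac12\int|f'|\Big).
\]
\end{lem}

\begin{proof}
By passing to Fej\'er means, we may assume that $f$ is a trigonometric polynomial. The functions $\varphi_k=z\Phi_k/\Phi_k^*$ are Blaschke products. So in the open disc
\[
\log\chi_n=\sum_{k=0}^{n-2}\log(1-\alpha_k\varphi_k)+\log(1-\omega\varphi_{n-1}),
\]
and each term has imaginary part bounded by $\pi/2$. By rotation invariance, each term is centred given the variables $\alpha_l$ that precede it.

Let $\mathcal L(F)=\lim_{r\uparrow1}\frac1\pi\int_0^{2\pi}f'(\theta)\im F(re^{\ii\theta})\,d\theta$. This functional depends on finitely many Taylor coefficients of $F$. Expanding the logarithm of $\chi_n(z)=\prod_j(1-ze^{-\ii\theta_j})$ gives $S_n(f)=\mathcal L(\log\chi_n)$. Hence $Y=\mathcal L(\log\Phi^*_{n-1})$ satisfies
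\[
S_n(f)\le Y+\frac12\int|f'|,\qquad Y=\EE[S_m(f)\mid\alpha_0,\dots,\alpha_{n-2}]\quad(m\ge n).
\]
Jensen's inequality and \eqref{szego} finish the proof.
\end{proof}

Consider the trapezoidal functions of height $1$ with integer corners and ramps of length $1$, together with the constants $0$ and $1$. There are $O(n^2)$ of them, and they satisfy $\sum_kk|\hat f_k|^2\le C\ln n$ and $\int|f'|\le2$. The indicator of any arc lies between two of them whose integrals differ by $O(1)$. Lemma \ref{laplace} and Chernoff's bound give
\begin{equation}\label{circrig}
\PP\Big(\sup_{\text{arcs }A}\big|\#\{\text{points in }A\}-|A|\big|>u\Big)\le Cn^2e^{-cu^2/\ln n}.
\end{equation}

The next lemma shows that extreme gaps do not cluster.

\begin{lem}\label{two}
Let $n\ge4$, $0<s\le1$ and $2\le t\le n$. Put $e_1=Cn^2s^{\beta+1}$ and $e_2=ne^{-at^2+Ct}$, with $C$ large enough. For the normalized gaps of $\CE_n$:
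\begin{enumerate}
\item two gaps are smaller than $s$ with probability at most $e_1^2$;
\item two gaps are larger than $t$ with probability at most $e_2^2$;
\item one gap is smaller than $s$ and another is larger than $t$ with probability at most $e_1e_2$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Label the points exchangeably. Given the other points, the position of one point has density proportional to $|P(x)|^\beta$, where $P(x)=\prod_j(e^{2\pi\ii x/n}-e^{\ii\theta_j})$ is the product over the other points. Bernstein's inequality gives $|P'|\le2\pi\|P\|_\infty$. It follows that
\begin{equation}\label{nik}
\int_0^n|P|^p\,dx\ge c_p\|P\|_\infty^p\qquad(p>0),
\end{equation}
and that $|P|\le2\pi s\|P\|_\infty$ within distance $s$ of a zero. So the conditional probability that this point lies within $s$ of another one is at most $Cns^{\beta+1}=e_1/n$. In particular, some pair is at distance less than $s$ with probability at most $e_1$.

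If two gaps are smaller than $s$, one can remove a point lying within $s$ of another in such a way that the remaining points still contain a close pair. A union bound over the removed point gives (1).

(2) Fix $k\in\{1,2\}$ disjoint open arcs of length $2r=t-1$. Let $\phi(x)=\sqrt{(r^2-x^2)_+}$. We have $\int\phi=\pi r^2/2$. The classical identity $(-\Delta)^{1/2}\phi=1$ on $(-r,r)$ gives
\[
\iint_{\RR^2}\frac{(\phi(x)-\phi(x'))^2}{(x-x')^2}\,dx\,dx'=2\pi\int\phi=\pi^2r^2 .
\]
Let $f$ be $-\pi\beta$ times the sum of the translates of $\phi$ supported by the $k$ arcs, viewed as an $n$-periodic function on $\RR$. Douglas' formula reads
\[
\sum_{l\ge1}l|\hat f_l|^2=\frac1{8\pi^2}\int_0^n\!\int_\RR\frac{(f(x)-f(x'))^2}{(x-x')^2}\,dx'\,dx .
\]
The translates are nonnegative and have disjoint supports, so the cross terms are nonpositive. Hence $\frac2\beta\sum_ll|\hat f_l|^2\le k\beta\pi^2r^2/4$.

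If the arcs contain at most one point in total, then $S_n(f)\ge k\beta\pi^2r^2/2-\pi\beta r$. By Lemma \ref{laplace}, this has probability at most
\begin{equation}\label{hole}
\exp(-k\beta\pi^2r^2/4+Cr)\le\exp(-kat^2+Ct).
\end{equation}
A gap larger than $t$ contains such an arc with an integer left endpoint. A union bound with $k=2$ gives (2).

(3) Remove one point of the close pair. The remaining points leave one of the $n$ arcs with integer left endpoint empty. For a given label of the removed point, this has probability at most $e_2$, by \eqref{hole} with $k=1$. Multiply by the conditional bound $e_1/n$ and sum over the labels.
\end{proof}

The constant in the last lemma appears in \cite{FW2} for integer $\beta$. For the short distance behaviour of the correlation functions of $\Sine$, see \cite{AN}.

\begin{lem}\label{smallcirc}
If $n\to\infty$ and $n^5s^{\beta\wedge1}\to0$, then $\nu_n([0,s))\sim D_\beta s^{\beta+1}/(\beta+1)$.
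\end{lem}

\begin{proof}
Put $q_j=\Gamma(1+j\beta/2)$. Let $P$ be the polynomial of the previous proof, built now on the points of a $\CE_{n-2}$. By the Dyson and Morris integrals \cite{For}, the normalizing constant of $\CE_n$ is $(2\pi)^nq_n/q_1^n$, and
\[
\EE|P(0)|^{2\beta}=\prod_{j=0}^{n-3}\frac{q_jq_{j+4}}{q_{j+2}^2}=\frac{q_1}{q_2q_3}\,\frac{q_nq_{n+1}}{q_{n-2}q_{n-1}} .
\]
The two-point function of $\CE_n$ at distance $x$ is
\[
\rho_2(x)=\frac{n-1}n\,\frac{q_1^2q_{n-2}}{q_n}\,|1-e^{2\pi\ii x/n}|^\beta\ \EE\big[|P(0)|^\beta|P(x)|^\beta\big].
\]
For $0\le x\le s$, Bernstein's inequality gives $\big||P(x)|^\beta-|P(0)|^\beta\big|\le Cs^{\beta\wedge1}\|P\|_\infty^\beta$. By \eqref{nik} and rotation invariance, $\EE\|P\|_\infty^{2\beta}\le Cn\,\EE|P(0)|^{2\beta}$. Since $q_{n+1}/q_{n-1}\sim(\beta n/2)^\beta$, we obtain $\rho_2(x)\sim D_\beta x^\beta$, uniformly on $(0,s]$.

The expected number of pairs at distance less than $s$ is $n\int_0^s\rho_2$. The expected number of consecutive such pairs is $n\nu_n([0,s))$. The two counts differ only if two gaps are smaller than $s$. By Lemma \ref{two}, the expectations differ by at most $n^2e_1^2=o(ns^{\beta+1})$.
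\end{proof}

\section{Appendix}\label{s5}

We prove the rigidity bound used in Corollary \ref{local}. For regular one-cut potentials it is contained in \cite{BEY}. The argument below covers Assumption \ref{assu}. It combines the use of Lagrange polynomials for log-gases, as in \cite{Am}, with the potential theory behind the discrepancy estimates of \cite{Bl,To}.

\begin{prop}\label{rig}
Let $D(x)=\#\{j:\lambda_j\le x\}-N\mu_V((-\infty,x])$. For $\xi\in(0,1)$ and $N$ large,
\[
\PP\big(\sup_x|D(x)|>N^\xi\big)\le\exp(-N^{\xi/3}).
\]
\end{prop}

\begin{proof}
Let $S$ be the support of $\mu_V$ and $U(z)=\int\ln|z-x|\,d\mu_V(x)$. Since $\rho$ is bounded, $U$ is H\"older continuous of order $1/2$ on $\mathbb C$. After adding a constant to $V$, we have $V/2\ge U$ on $\RR$, with equality on $S$.

Let $P_j(z)=\prod_{k\neq j}(z-\lambda_k)$ and $F_j=|P_j|e^{-NV/2}$, the particles being labelled exchangeably. Given the other particles, $\lambda_j$ has density proportional to $F_j^\beta$. By Markov's inequality for polynomials, any interval $J$ contains a subinterval of length $|J|/(4N^2)$ on which $|P_j|\ge\frac12\max_J|P_j|$.

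For $|x|\ge1$, Chebyshev's bound gives $|P_j(x)|\le(2|x|)^N\max_{[-1,1]}|P_j|$. So the conditional density at $x$ is at most $C^N|x|^{\beta N}e^{-\beta NV(x)/2}$. Hence, with probability at least $1-e^{-N}$, all the particles lie in a fixed compact interval $J_0\supset S$.

On subintervals of $J_0$ of length $1/N$, the weight $e^{-NV/2}$ varies by a bounded factor. So $\int F_j^\beta\ge cN^{-3}\max_{J_0}F_j^\beta$. Let $T=N^{\xi/2}$. With probability at least $1-e^{-N}-CN^4e^{-\beta T}$,
\begin{equation}\label{fek}
\lambda_j\in J_0\quad\text{and}\quad\max_{J_0}F_j\le e^TF_j(\lambda_j)\qquad\text{for all }j .
\end{equation}
We work on this event from now on.

Since $P_j(\lambda_k)=0$ for $k\ne j$, Markov's inequality on an interval of length $1/N$ gives $|\lambda_j-\lambda_k|\ge ce^{-T}N^{-3}$. Let
\[
u(z)=\sum_j\ln|z-\lambda_j|-NU(z),\qquad m=\max_Su .
\]
The function $u$ is subharmonic off $S$ and vanishes at infinity. So $u\le m$ everywhere, and $m\ge0$. By \eqref{fek}, for every $j$,
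\[
e^m\le|J_0|\,e^T|P_j(\lambda_j)|\,e^{-NU(\lambda_j)} .
\]
Let $r=e^{-T}N^{-5}$. On the circle $|z-\lambda_j|=r$, the separation of the particles gives $|P_j(z)|\ge|P_j(\lambda_j)|/2$. Hence $u\ge m-2T-C\ln N\ge m-3T$ on this circle.

Outside these $N$ discs, $u$ is superharmonic, including at infinity. So $u\ge m-3T$ there. Evaluating at infinity gives $m\le3T$. Thus $|u|\le3T$ for $\im z\ge r$.

Let $\tilde D$ be the Poisson extension of $D$ to the upper half-plane. Up to sign, $\pi\tilde D$ is the harmonic conjugate of $u$. So $|\nabla\tilde D(z)|\le CT/\im z$ for $\im z\ge N^{-2}$. Also $|\tilde D(x+\ii N)|\le C$, since $|D|\le N$ and $D$ vanishes outside $J_0$. Integrating vertically gives $|\tilde D(x+\ii N^{-2})|\le CT\ln N$.

Finally, $D(x')\ge D(x)-C$ when $0\le x'-x\le2/N$, and the Poisson kernel at height $N^{-2}$ has mass at most $1/N$ outside $[-1/N,1/N]$. Therefore
\[
\tilde D(x-N^{-1}+\ii N^{-2})-C\le D(x)\le\tilde D(x+N^{-1}+\ii N^{-2})+C .
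\]
So $\sup|D|\le CT\ln N\le N^\xi$.
\end{proof}

\end{document}
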